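\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lessapprox}

\title{On the rigidity of fully twisting three-dimensional perfect fluid equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Grad's conjecture near an open set of twisting steady Euler flows in the periodic cylinder. Take a generic swirling jet whose frequency vector turns through more than half a revolution between the axis and the wall. Every fibered steady flow close to it in $C^K$ is invariant under rotations about, and translations along, some vertical line. No boundary condition, symmetry or analyticity is assumed. When the Bernoulli function of the jet is monotone, this describes all nearby steady flows, and no non-circular cylinder is a Bernoulli surface of any of them. The threshold of half a revolution is sharp. We also prove rigidity for a class of equilibria whose plasma pressure peaks on the axis.
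\end{abstract}

\section{Introduction}

A steady flow of a perfect fluid is a solution of
\begin{equation}\label{euler}
u\cdot\nabla u+\nabla p=0,\qquad \div u=0 .
\end{equation}
With the Bernoulli function $H=\frac12|u|^2+p$, the first equation reads $u\times\curl u=\nabla H$. It therefore also describes a magnetic field $u$ in balance with a plasma pressure $-H$. We say that $u$ is \emph{fibered by} a function $\Psi$ if
\[
u\cdot\nabla\Psi=\curl u\cdot\nabla\Psi=0 .
\]
One may always take $\Psi=H$. By Arnol'd's theorem \cite{A66}, the closed regular levels of $H$ are tori on which the motion is linear. The flow \emph{twists} if the ratio of the two frequencies changes from torus to torus. The orbits are then ergodic on almost every torus, and closed on a dense set of resonant tori.

Each resonant torus imposes solvability conditions. This led Grad \cite{G67,G85} to predict that smooth families of such equilibria exist only in the presence of symmetry; see \cite{CDG} for a precise version. Drivas, Elgindi and Ginsberg \cite{DEG}, building on Lortz \cite{L70}, showed that a rotating column with closed orbits can be deformed to fit an infinite-dimensional family of periodic cylinders without continuous symmetry. They proposed that the conjecture be restricted to flows that are ergodic on most of their tori.

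Several counterexamples have appeared since. G\'omez-Serrano, Liehr and Taylor \cite{GLT} found smooth ones in solid tori, with closed orbits. Landreman \cite{La} found explicit analytic families, one of which twists; see also \cite{LS}. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} realized every knot type. Their flows are smooth when they do not twist, and have any prescribed finite regularity when the twist is small enough.

This leaves the question of whether Grad's mechanism ever does force symmetry. The symmetry theorems we know of for such flows either concern solutions that already depend on only two variables \cite{LZ,CDG,HN,CEW}, or assume an extra equation, such as $u\cdot\nabla p=0$ in \cite{PS}. Here we show that the resonances alone force symmetry, on an open set of flows in the geometry of \cite{DEG}.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $C_R=\{r<R\}\times\mathbb T\subset\mathbb R^2\times\mathbb T$. A \emph{columnar flow} is a field
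\[
\Omega(r)\,\pa_\theta+W(r)\,\pa_z .
\]
Every columnar flow solves \eqref{euler}. Its Bernoulli function $H$, its twist $\tau$ and its Suydam function $S$ \cite{S58} are given by
\[
H'=\Omega\,(r^2\Omega)'+WW',\qquad \tau=W\Omega'-\Omega W',\qquad S=-\frac{2\Omega^2H'}{r\tau^2}.
\]
Fix $0<R_0<R_1$ and a smooth columnar flow $u_*$ on $\overline{C_{R_1}}$. We use three conditions on $u_*$.
\begin{itemize}
\item[] \textbf{(H1)} $\tau\neq0$ on $(0,R_1]$, and the vector $(\Omega,W)$ turns through an angle greater than $\pi$ as $r$ runs from $0$ to $R_0$.
\item[] \textbf{(H2)} $H''(0)<0$, and $\Omega(0)/W(0)$ is not an integer.
\item[] \textbf{(H3)} At each $r\in(0,R_0)$ with $\Omega\neq0$ and $W/\Omega\in\mathbb Q$, we have $S\neq j(j+1)$ for $j=0,1,2,\dots$
\end{itemize}
The inequality in (H2) says that the core is a jet. It forces $W(0)\ne0$, since $H''(0)=2\Omega(0)^2+W(0)W''(0)$.

\begin{thm}\label{main}
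Assume \textup{(H1)--(H3)}. There are $K\in\mathbb N$ and $\ve_0>0$ with the following property. Let $M$ be a connected open set with $C_{R_0}\subset M\subset C_{R_1}$. Let $u$ be a steady flow on $M$, fibered by $\Psi$, with
\begin{equation}\label{close}
\|u-u_*\|_{C^K(M)}+\|\Psi-r^2\|_{C^K(M)}\le\ve_0 .
\end{equation}
Then, after a small horizontal translation, $u$ is columnar and $\Psi$ is radial on the largest cylinder $C_R$ contained in $M$. If $\Psi$ extends continuously to a constant on $\pa M$, then $M=C_R$.
\end{thm}

If $H'/r$ has no zeros, then $r^2$ is a smooth function of the Bernoulli function of $u_*$. Composing this function with the suitably normalized Bernoulli function of any nearby steady flow gives a $\Psi$ close to $r^2$. Hence:

\begin{cor}\label{cor}
Assume also that $H'<0$ on $(0,R_1]$. Then every steady flow on $M$ that is close enough to $u_*$ in $C^K$ is, after a translation, columnar on the largest $C_R\subset M$. If its Bernoulli function is constant on $\pa M$, then $M$ is a round cylinder.
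\end{cor}

The first conclusion needs no boundary condition. The only way to deform $u_*$ is to move its axis and to change the two profiles.

Conditions (H1) and (H2) are open, and (H3) is residual among flows satisfying them. Indeed, one can change $S$ at any given radius with $\Omega\ne0$, without changing $W/\Omega$, by multiplying $(\Omega,W)$ by a positive function. An explicit example, with $R_0=2$ and $R_1=3$, is
\begin{equation}\label{example}
(\Omega,W)=e^{-Ar^2}\big(\sin(1+r^2),\,\cos(1+r^2)\big).
\end{equation}
Here $\tau=2r(\Omega^2+W^2)$ and $H'=2r\,[\Omega^2+(r^2-1)\Omega W-A(r^2\Omega^2+W^2)]$. Wherever $\Omega\ne0$, the function $S$ is affine and nonconstant in $A$. So Corollary \ref{cor} applies for all large $A$ outside a countable set.

The angle $\pi$ cannot be lowered.

\begin{thm}\label{sharp}
Suppose that $(\Omega,W)$ does not vanish on $[0,R_1]$ and that its directions lie in an arc shorter than $\pi$. Then, for all $K$ and $\ve_0$, there is a smooth fibered steady flow on $C_{R_1}$ that satisfies \eqref{close} and is not columnar about any axis.
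\end{thm}

In Theorem \ref{main} the plasma pressure $-H$ has a local minimum on the axis, although it need not be monotone. We can also treat pressure that peaks on the axis, if the twist is strong in some layer. No genericity is needed in this case.

\begin{thm}\label{peaked}
Suppose that $H'/r>0$ and $\tau/r\neq0$ on $[0,R_1]$. Suppose that $(\Omega,W)$ turns through more than $2\pi$ on an interval $[b_1,b_2]$ with $b_2\le(1+10^{-4})b_1$ and $2b_2\le R_0$. Then the conclusions of Corollary \ref{cor} hold, for some $K$, for all $C^\infty$ steady flows close enough to $u_*$ in $C^K$.
\end{thm}

The constant $10^{-4}$ is not optimized. Examples come from \eqref{example} by replacing $1+r^2$ with a suitable increasing function of $r^2$ and taking $-A$ large.

At the linear level the mechanism is classical \cite{S58,N60}. Under (H1), each Fourier mode $k$ is resonant at some radius, and a mode that is smooth there must vanish. The difficulty is nonlinear. Smallness has to be carried outward from the resonant radius through an elliptic Cauchy problem, at a cost $e^{C|k|}$, while $u$ has only finitely many derivatives. Let $a(r)$ be the size of the non-columnar part of the solution in $C_r$. For suitable radii $b<b+g$ we prove
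\begin{equation}\label{two}
a(b)\le a(b+g)^{3/2},\qquad a(b+g)\le a(b)^{3/4}.
\end{equation}
Since $a$ is small, these force $a=0$. The second is a nonlinear form of Hadamard's three circles inequality. The first holds because the exponent in the cost of continuation is a \emph{norm} in $k$. By the triangle inequality, the quadratic terms then decay just fast enough to pay that cost. The theorem is similar in spirit to the local Birkhoff conjecture for billiards \cite{ADK,KS}, where one resonance is used for each Fourier mode of the boundary.

We close with what is not proved. Our results are local and concern periodic cylinders, not tori in $\mathbb R^3$. The flows in Theorem \ref{sharp} are helically symmetric, so they are consistent with Grad's conjecture. We do not decide the conjecture near columnar flows that twist by less than $\pi$.

\section{Steady Euler and Newcomb Variables}

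Let $u$ be a steady flow on $C_R$, fibered by $\Psi$ and satisfying \eqref{close}. Average $\Psi$ and the cylindrical components of $u$ over $(\theta,z)$. The radial component averages to zero because $\div u=0$. We obtain a function $\bar\Psi(r)$ and a columnar flow $\bar u$.

From now on $\Omega,W,H',\tau,S$ refer to $\bar u$. The functions $\Omega$, $W$, $\Omega'/r$ and $W'/r$ are $C^{K-3}$-close to those of $u_*$, and $\bar\Psi'/r$ is close to $2$. Set
\[
U=(v,\psi)=(u-\bar u,\ \Psi-\bar\Psi),\qquad
Q=(v\cdot\nabla v,\ v\cdot\nabla\psi,\ \curl v\cdot\nabla\psi).
\]
We must show that $U=0$. Write $U_k(r)$ and $Q_k(r)$ for the coefficients of $e^{i(m\theta+nz)}$ in the frame $e_r,e_\theta,e_z$, where $k=(m,n)$. Then $U_0=0$. For $k\ne0$ put
\[
\kappa=\Big(\frac{m^2}{r^2}+n^2\Big)^{1/2},\qquad e=(\mu,\nu)=\frac{(m/r,\,n)}{\kappa},\qquad e^\perp=(-\nu,\mu),
\]
\[
F=m\Omega+nW,\qquad f=F/\kappa,\qquad \zeta=2\Omega+r\Omega',\qquad w=(\zeta,W').
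\]
A zero of $f$ in $r>0$ is a \emph{resonant radius} for $k$.

Drop the index $k$, and write $v_\parallel=(v_\theta,v_z)$ and $Q=(Q^r,Q^\parallel,Q^1,Q^2)$. The equations for the mode $k$ are
\begin{gather}
iFv_r-2\Omega v_\theta+p'=-Q^r,\qquad iFv_\parallel+v_rw+i\kappa p\,e=-Q^\parallel,\label{mom}\\
r^{-1}(rv_r)'+i\kappa\, e\cdot v_\parallel=0,\label{divk}\\
iF\psi+\bar\Psi'v_r=-Q^1,\qquad i\kappa\,e^\perp\cdot(\bar\Psi'v_\parallel-\psi w)=-Q^2.\label{fib}
\end{gather}
We use the unknown $P=(\xi,y)$, where
\[
\xi=-\psi/\bar\Psi',\qquad y=2\mu\Omega\xi-e\cdot(v_\parallel+\xi w).
\]
Thus $\xi$ is the radial displacement of the invariant surfaces. From \eqref{fib} and the $e$-component of the second equation in \eqref{mom},
\begin{equation}\label{recover}
v_r=iF\xi+q_1,\qquad v_\parallel=-\xi w+(2\mu\Omega\xi-y)e+q_2e^\perp,\qquad p=f(y-2\mu\Omega\xi)+q_3,
\end{equation}
where
\[
q_1=-\frac{Q^1}{\bar\Psi'},\qquad q_2=\frac{iQ^2}{\kappa\bar\Psi'},\qquad q_3=\frac i\kappa\, e\cdot(Q^\parallel+q_1w).
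\]
Insert this in \eqref{divk} and in the first equation of \eqref{mom}, using $\kappa\,e\cdot w=F'+2\kappa\mu\Omega$. The result is Newcomb's equation \cite{N60} with a source $s=(s_1,s_2)$:
\begin{equation}\label{newcomb}
\frac fr(r\xi)'=y+s_1,\qquad (fy)'=E\xi+s_2 .
\end{equation}
The source is
\[
s_1=\frac{i(rq_1)'}{r\kappa},\qquad s_2=2\mu\Omega s_1-iFq_1-2\nu\Omega q_2-q_3'-Q^r,
\]
and the coefficient is
\begin{equation}\label{E}
E=F^2-2\Omega\zeta+4\mu^2\Omega^2+r\Big(\frac{2\mu\Omega f}{r}\Big)'
=F^2-\frac{2\nu^2H'}{r}+\frac{2rFF'-4m\nu^2\Omega F}{m^2+n^2r^2}.
\end{equation}
Write $|h|_j=\sum_{i\le j}|h^{(i)}|$, which is a function of $r$. Away from the axis we have, pointwise and for each fixed $j$,
\begin{equation}\label{dictionary}
|P|\le C|U_k|,\qquad |U_k|\le C|k||P|+C|Q_k|,\qquad |s|_j\le C|k|\,|Q_k|_{j+1}.
\end{equation}

We treat the axis with an energy inequality on a small interval $(0,r_1]$. When $m=0$, the value $\psi(0)$ need not vanish, but \eqref{fib} gives $|\psi(0)|\le C|Q^1(0)|$. In that case we replace $\psi$ above by $\psi-\chi\psi(0)$, where the cutoff $\chi$ equals $1$ near $0$ and is supported in $r<r_1/2$. This changes $Q^1$ and $Q^2$ by terms of size $C|k||Q^1(0)|$, and it changes nothing for $r\ge r_1/2$. With this convention $P$ is bounded near the axis, and $Q^1(0)=Q^2(0)=0$, for every $k$.

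\begin{lemma}\label{core}
Assume \textup{(H2)}. If $r_1$ and $\ve_0$ are small, then for all $k\neq0$ and $0<t\le r_1$,
\begin{equation}\label{coreineq}
c\int_0^t r^3|P|^2\,dr\le \big[rf\Re(\bar\xi y)\big]_{r=t}+G^2,\qquad G:=C|k|^C\|Q_k\|_{C^3[0,r_1]} .
\end{equation}
Moreover $|U_k|\le C|k||P|+G$ on $(0,r_1]$.
\end{lemma}

\begin{proof}
We first bound the sources. The $m$-th Fourier coefficient of a smooth scalar vanishes on the axis to order $|m|$. That of a smooth vector field vanishes there when $|m|\ge2$. Hence $\|q_1\|_{C^2}+\|\kappa q_2\|_{C^2}\le G$, and $q_1(0)=0$ when $|m|\ge2$. Also $q_1(0)=0$ when $m=0$, since then $v_r(0)=\xi(0)=0$.

For $m\ne0$ we have $r\kappa\ge1$, and $e/\kappa=(mr,nr^2)/(m^2+n^2r^2)$ vanishes at $r=0$ and has derivative at most $C|k|^C$. For $m=0$, both $e$ and $\kappa$ are constant. After enlarging $C$, we obtain
\[
|s|\le G\quad\text{for all }m,\qquad |s|\le rG\quad\text{for }|m|\ge2 .
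\]
The bound on $U_k$ follows from \eqref{recover}.

By \eqref{newcomb},
\begin{equation}\label{energy}
\big(rf\Re(\bar\xi y)\big)'=r\big(|y|^2+E|\xi|^2+\Re(\bar s_1y+\bar\xi s_2)\big).
\end{equation}
Near the axis, $-H'/r$, $|\Omega|$ and $|W|$ are bounded below, and $|F'|\le Cr|k|$.

Let $m\ne0$. Then $|k|\le C(|F|+|n|)$ and $|\nu|\le r|n|/|m|\le Cr(1+|F|)$. So the last fraction in \eqref{E} is at most $Cr(F^2+|\nu||F|)$ in modulus, and $E\ge c(F^2+\nu^2)$ for small $r_1$. If $|F|$ is small, then $|m|\le C|n|$ and hence $|\nu|\ge cr$. Thus $E\ge cr^2$. If $|m|=1$, then $|F|\ge c$ because $\Omega(0)/W(0)\notin\mathbb Z$, so $E\ge c$. In both cases \eqref{coreineq} follows by integrating \eqref{energy} and using Young's inequality.

Let $m=0$. Then $E\ge-C$ and $|f|=|W|\geq c$. The first equation of \eqref{newcomb} gives
\[
\int_0^tr|\xi|^2\,dr\le Ct^2\int_0^tr(|y|^2+G^2)\,dr .
\]
For small $r_1$ this absorbs the negative term, and \eqref{coreineq} follows again.
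\end{proof}

\section{The resonant radii}

We now study \eqref{newcomb} on a compact interval $I\subset(0,\infty)$ on which $\tau\ne0$. The functions $f$, $\kappa/|k|$ and $E-F^2$ have derivatives bounded uniformly in $k$. The pair $(F,F')/\kappa$ is the image of the unit vector $e$ under a matrix of determinant $-r\tau$. Therefore
\begin{equation}\label{simple}
f^2+f'^2\ge c\qquad\text{on } I,\text{ uniformly in }k.
\end{equation}

At a resonant radius $r_*$, the vector $k$ is parallel to $(W,-\Omega)$. So $\nu^2/f'^2=\Omega^2/\tau^2$ there, and \eqref{E} gives $E=f'^2S$. In the variable $x=\Lambda(r-r_*)$, for any $\Lambda>0$, the system takes the form
\begin{equation}\label{fuchs}
xP_x=A(x)P+\tilde s,\qquad A(0)=\begin{pmatrix}0&1/f'\\ f'S&-1\end{pmatrix}.
\end{equation}
The eigenvalues $\sigma$ of $A(0)$ solve $\sigma(\sigma+1)=S$. Fix an integer $J\ge3$ such that $|A(0)|\le J-2$ for all $k$ and all resonant radii in $I$. This $J$ does not depend on $K$.

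\begin{lemma}\label{sing}
Let $P$ solve \eqref{fuchs} on a compact interval containing $0$, with $A\in C^J$.
\begin{itemize}
\item[(a)] If $P\in C^{J+1}$, then $\|P\|_{C^J}\le C(\|P\|_{C^0}+\|\tilde s\|_{C^J})$. The constant depends only on $J$, on $\|A\|_{C^J}$, and on upper and lower bounds for the length of the interval.
\item[(b)] If $\tilde s=0$ and $P\in C^{J-1}$ is not identically zero, then $S=j(j+1)$ for an integer $j\ge0$, and $P(x)\neq0$ for all $x\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $T=P^{(J)}$ satisfies $xT'+JT=AT+h$, where $|h|\le C(\|P\|_{C^{J-1}}+\|\tilde s\|_{C^J})$. Hence
\[
T(x)=\int_0^1t^{J-1}(AT+h)(tx)\,dt .
\]
On a neighborhood of $0$ where $|A|\le J-1$, this gives $\sup|T|\le\sup|h|$. Elsewhere the equation is regular. Interpolating the $C^{J-1}$ norm proves (a).

For (b), take a side of $0$ on which $P\neq0$. There $|xP'|\le(J-1)|P|$ near $0$, so $|P|\ge c|x|^{J-1}$. The Taylor polynomial of $P$ of degree $J-1$ is therefore nonzero. Its lowest term $x^jP_j$ satisfies $A(0)P_j=jP_j$. This term also shows that $P$ is nonzero on each side of $0$.
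\end{proof}

The next lemma is the main linear estimate. It says that \eqref{newcomb} behaves like $\xi''=\kappa^2\xi$, and that a resonant radius acts as a boundary condition.

\begin{lemma}\label{weighted}
Given $\ve,c_0\in(0,1)$, there are $C$ and $\Lambda_0$ with the following property. Let $P\in C^{J+1}$ solve \eqref{newcomb} on $[r_-,r_+]\subset I$, and let $Y>0$ be a Lipschitz function with $|s|_J\le Y$.
\begin{itemize}
\item[(i)] Let $\Lambda=|k|\ge\Lambda_0/(r_+-r_-)$ and $|Y'|\le(1-\ve)\kappa Y$. Suppose that each endpoint satisfies one of the following:
\begin{itemize}
\item[$(\alpha)$] it is a resonant radius;
\item[$(\beta)$] $|P|\le Y$ within distance $1/\Lambda$ of it;
\item[$(\gamma)$] it is $r_-$, and there $|f|\ge c_0$ and $f\Re(\bar\xi y)\ge-Y^2$.
\end{itemize}
Then $|P|\le C\Lambda Y$ on $[r_-,r_+]$.
\item[(ii)] Let $\Lambda\ge\max(|k|,\Lambda_0)$ and $Y'=(\kappa+\ve\Lambda)Y$. Suppose that $(\beta)$ holds at $r_-$. Then $|P|\le C\Lambda Y$ on $[r_-,r_+-1/\Lambda]$. The same holds with the direction of $r$ reversed.
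\end{itemize}
The constants depend on $\bar u$ only through $\min_I|\tau|$ and a $C^{J+5}$ bound.
\end{lemma}

\begin{proof}
In (ii), first use \eqref{simple} to move $r_+$ to the left by at most $1/\Lambda$, so that $\Lambda|f(r_+)|\ge c$. In both parts it then suffices to prove $\langle P\rangle\le CY$, where
\[
\langle P\rangle=|\xi|+\frac{|y|}{1+\Lambda|f|}.
\]
If this fails, there is a sequence of counterexamples with $\Lambda_0\to\infty$ and $\max\langle P\rangle/Y\to\infty$. Divide $P$ by $\langle P\rangle$ at a maximum point, and dilate by $\Lambda$ about that point. The sources tend to zero in $C^J_{\rm loc}$. Pass to a subsequence along which the dilated intervals converge, and $\kappa/\Lambda\to\lambda\ge0$ at the maximum point. In (i), $\lambda>0$ and the limiting interval is unbounded. There are two cases.

If $\Lambda|f|\to\infty$ at the maximum point, use the unknowns $\xi$ and $y/(\Lambda f)$. They converge locally uniformly to $\xi$ and $\xi_x$, where
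\begin{equation}\label{lim1}
\xi_{xx}=\lambda^2\xi .
\end{equation}
Otherwise, by \eqref{simple}, $\Lambda f$ converges to a nonconstant affine function. Put its zero at $x=0$. If this zero is interior to the limiting interval, or is an endpoint of type $(\alpha)$, then Lemma \ref{sing}(a) gives convergence in $C^{J-1}$ near it. Away from the zero the equation is regular. The limit satisfies $y=f'x\xi_x$ and
\begin{equation}\label{lim2}
(x^2\xi_x)_x=(\lambda^2x^2+S)\xi,
\end{equation}
with constants $f'\ne0$ and $S$.

In both cases the limit is not zero. Indeed, the maximum point is at distance at least $1$ from any endpoint of type $(\beta)$. Endpoints of type $(\gamma)$, and the right endpoint in (ii), are regular points of the limiting equation. So the convergence is uniform near the maximum point.

An endpoint of type $(\beta)$ cannot stay at finite distance. If it did, the limit would vanish on an interval, and hence everywhere by Lemma \ref{sing}(b).

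In (ii), the limit is therefore defined for $x\to-\infty$, where it is $O(e^{(\lambda+\ve)x})$. No nonzero solution of \eqref{lim1} or \eqref{lim2} decays so fast. The limit vanishes near $-\infty$, and so everywhere. This is a contradiction.

In (i), the limit is $O(e^{(1-\ve)\lambda|x|})$. Consider \eqref{lim1} first. On the whole line it has no such solution. The remaining possibility is a half-line $[x_0,\infty)$ with an endpoint of type $(\gamma)$, at which $\Re(\bar\xi\xi_x)\ge0$. But $\xi$ must be a multiple of $e^{-\lambda x}$, so $\xi=0$.

For \eqref{lim2}, the limiting interval is unbounded and contains $0$. By Lemma \ref{sing}(b), $S=j(j+1)$, and on each side of $0$ the function $\xi$ is a nonzero solution that is bounded at $0$. It is thus a multiple of the modified spherical Bessel function $i_j(\lambda x)$, which grows like $e^{\lambda|x|}/|x|$. This contradicts the growth bound.
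\end{proof}

Finitely many low modes remain. They include the translations of the axis, which we now remove.

Assume (H1)--(H3). Choose $b<R_0$ and $r_1$ so that Lemma \ref{core} applies and the frequency vector of $u_*$ turns by more than $\pi$ on $[2r_1,b]$. Choose them also so that $b$ and $r_1/2$ avoid the countably many resonant radii of $u_*$. For small $\ve_0$,
\begin{equation}\label{allres}
\text{every $k\neq0$ has a resonant radius $r_k\in(2r_1,b)$ for $\bar u$.}
\end{equation}
Identify $\mathbb R^2$ with $\mathbb C$. The $(1,0)$ coefficient of $|x+x_0|^2$ on $\{r=r_1\}$ is $r_1\bar x_0$. By the inverse function theorem, a translation of size $O(\ve_0)$ arranges that
\begin{equation}\label{center}
\psi_{(\pm1,0)}(r_1)=0 .
\end{equation}
Since $u_*$ is smooth, \eqref{close} still holds on the largest $C_R\subset M$, with $C_K\ve_0$ in place of $\ve_0$.

\begin{lemma}\label{low}
Given $k_0$, if $\ve_0$ is small then for $0<|k|\le k_0$,
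\[
\sup_{[r_1/2,b]}|P|\le C\|Q_k\|_{C^{J+1}[0,b]} .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $k$ fixed and $\ve_0\to0$ along which, after normalization, the left side equals $1$ and $\|Q_k\|_{C^{J+1}}\to0$. By Lemma \ref{sing}(a), a subsequence converges to a nonzero $C^{J-1}$ solution on $[r_1/2,b]$ of the homogeneous system for $u_*$.

If $n\neq0$, then at a resonant radius $\Omega\ne0$ and $W/\Omega=-m/n$. Lemma \ref{sing}(b) now contradicts (H3).

If $n=0$, the system reduces to
\begin{equation}\label{planar}
(r^3\Omega^2\xi')'=(m^2-1)\,r\,\Omega^2\xi .
\end{equation}
This is regular on $(0,r_1]$, so the convergence extends to compact subsets of that interval. By \eqref{coreineq}, $|r\xi|$ is nondecreasing there. The exponents of \eqref{planar} at the axis are $-1\pm|m|$, so $\xi$ is the regular solution. Multiply \eqref{planar} by $\bar\xi$ and integrate from $0$ to a zero of $\Omega$ in $(2r_1,b)$. This gives
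\[
\int\Omega^2\big(r^3|\xi'|^2+(m^2-1)r|\xi|^2\big)\,dr=0 .
\]
Hence $\xi=0$ on this interval, where for $|m|=1$ we also use \eqref{center}. By Lemma \ref{sing}(b), $P=0$ everywhere, which is a contradiction.
\end{proof}

\section{The rigidity iteration}

The linear estimates lose derivatives and powers of $|k|$. We first explain why these losses are harmless for large $K$.

Let $\delta>0$ be small, let $N\ge2$ be independent of $K$, and set $\eta=\delta^{N/K}$. We write
\[
X\la Y\quad\text{if}\quad X\le C_K\,\delta^{-C/K}\,Y,
\]
where $C$ is independent of $K$, and both constants are independent of $\delta$ and $k$. Fixed powers of $1/\eta$ are $\la1$. Since $|\pa_r^jU_k|\le C_K|k|^{j-K}$, the modes with $|k|>1/\eta$ contribute $\la\delta^N$ to $U$, to $Q$, and to any fixed number of their derivatives. So we need only consider $|k|\le1/\eta$. The number of such modes is $\la1$.

Let $I'\subset I''\subset[0,\infty)$ be intervals with $|I'|=\eta$ and $|I''|\le2\eta$, and let $\|h\|_{C^K(I'')}\le C_K$. Compare $h$ with its Taylor polynomial and use the equivalence of norms on polynomials. This gives
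\begin{equation}\label{interp}
\sup_{I''}|h^{(j)}|\le C_K\eta^{-j}\Big(\sup_{I'}|h|+\delta^N\Big),\qquad
\sup_{I'}|h|\le C_K\Big(\eta^{-2}\|r^{3/2}h\|_{L^2(I')}+\delta^N\Big).
\end{equation}
In particular, suppose that $Y\ge\delta^N$ and $|Y'|\le CY/\eta$. Then $|U_k|\la Y$ on an interval of length at least $\eta$ implies $|U_k|_j\la Y$ there, for each fixed $j$.

Fix $r_\flat\ge0$, and let $a(r)$ be the supremum of $|U|$ over radii in $[r_\flat,r]$. We start with the second inequality in \eqref{two}. It uses only that $\tau$ and $\bar\Psi'$ do not vanish on $I$.

\begin{lemma}\label{three}
Fix $c>0$. For large $K$ there is $\delta_0>0$ such that
\[
a(r+\rho)\le a(r)^{3/4}
\]
whenever $0<\rho\le r/1000$, $[r-c,r+10\rho]\subset I\cap[r_\flat,\infty)$ and $a(r+10\rho)\le\delta_0$. The same holds with the direction of $r$ reversed. The required size of $K$ depends only on $J$. The number $\delta_0$ depends also on $c$, $I$, lower bounds for $|\tau|$ and $|\bar\Psi'|$, and a $C^K$ bound for $(u,\Psi)$.
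\end{lemma}

\begin{proof}
We claim that for small $\delta$, uniformly in $r$ and $\rho$,
\begin{equation}\label{step}
a(r)\le\delta\ \text{ and }\ a(r+1.9\rho)\le\delta^{9/16}\quad\Longrightarrow\quad a(r+\rho)<\delta^{3/4}.
\end{equation}
Take $N=2$. If $\rho\le\eta$, then \eqref{interp} gives $a(r+\rho)\le C_K\delta$, which suffices.

Let $\rho>\eta$. By \eqref{interp} and \eqref{dictionary}, $|s|_J+|Q_k|\la\delta^{9/8}$ on $[r-c,r+1.9\rho]$. Put
\[
\kappa_+=\max\kappa+\ve|k|,\qquad \kappa_-=(1-\ve)\min\kappa,
\]
where the extrema are taken over $[r-\rho,r+2\rho]$. Choose $\ve$, depending only on $I$, so small that $\kappa_-\ge0.99\,\kappa_+$. Let $L=\log(1/\delta)$.

If $\kappa_+\rho\le0.23L$, apply Lemma \ref{weighted}(ii) on $[r-1/\Lambda,r+1.9\rho]$, with $\Lambda=|k|+C/\rho$ for a large fixed $C$. On $[r,r+\rho]$ this gives
\[
|P|\la\delta\,e^{\kappa_+\rho}\le\delta^{0.77}.
\]
If $\kappa_+\rho>0.23L$, then $|k|\rho$ is large. Apply Lemma \ref{weighted}(i) on $[r-1/|k|,r+1.9\rho]$, with $(\beta)$ at both ends and with $Y(t)$ a multiple of
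\[
\delta+\delta^{9/16}\exp\Big(-(1-\ve)\int_t^{r+1.9\rho}\kappa\Big).
\]
On $[r,r+\rho]$ this gives $|P|\la\delta^{0.76}$, because $9/16+0.9\cdot0.99\cdot0.23>0.76$. Summing over $k$, we get $a(r+\rho)\la\delta^{0.76}$. This proves \eqref{step} for large $K$.

Now let $t_0=r$ and $t_{j+1}=t_j+0.9^j\rho$, so that $t_j<r+10\rho$. Set
\[
x_j=(4/3)^j\log\big(1/a(t_j)\big)\in(0,\infty].
\]
Then $x_j\to\infty$, so the minimum is attained. Suppose that it is finite and attained at some $j\ge1$. With $\delta=a(t_j)^{4/3}$ we have $a(t_{j-1})\le\delta$ and $a(t_{j+1})\le\delta^{9/16}$. Then \eqref{step} gives $a(t_j)<a(t_j)$, which is absurd. Hence $x_1\ge x_0$, which is the assertion.
\end{proof}

We turn to the first inequality in \eqref{two}. Assume (H1)--(H3) and \eqref{center}. Take $r_\flat=0$, and fix
\[
g=\min\big(b/1000,\ (R_0-b)/20\big).
\]

\begin{lemma}\label{gain}
If $K$ is large and $\ve_0$ is small, then $a(b)\le a(b+g)^{3/2}$.
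\end{lemma}

\begin{proof}
Let $\delta=a(b+g)$. We may assume that $\delta>0$. For $0\le r\le b+g$ define
\[
\ell_k(r)=\int_{\max(r,r_1)}^{b+g}\Big(\frac{m^2}{t^2}+n^2\Big)^{1/2}dt .
\]
The integrand is a norm in $k$, so
\begin{equation}\label{subadd}
\ell_{k+k'}(r)\le\ell_k(r)+\ell_{k'}(r).
\end{equation}
Both $\ell_k(0)$ and $\ell_k(b)$ are comparable to $|k|$. We can therefore fix $\ve\in(0,\frac12)$, then $C_1$ and $C_2$, and then an integer $N$, such that for all $k$,
\begin{equation}\label{choices}
\ve\big(\ell_k(0)+R_1|k|\big)\le\ell_k(b),\quad |k|\le\tfrac12C_1\ell_k(b),\quad \ell_k(0)+R_1|k|\le C_2|k|,\quad N\ge2+C_1C_2 .
\end{equation}
By \eqref{simple}, each $k$ has a point $\sigma_k\in[r_1/2,r_1]$ with $|f(\sigma_k)|\ge c_0$, where $c_0>0$ is independent of $k$. Fix $k_0\ge\max(1/g,1/r_1)$ so large that, for $|k|\ge k_0$, Lemma \ref{weighted} applies with $\Lambda=|k|$ on all subintervals of $[r_1/2,b+g]$ of length at least $r_1$, and part (ii) applies on all subintervals. None of these choices depends on $K$.

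\medskip\noindent\emph{Step 1: exponential decay down to the level $\delta^N$.} We show by induction that, for $j=1,\dots,N$,
\begin{equation}\label{induct}
|U_k|\la Y_k^j:=\delta\,e^{-(1-\ve)\ell_k}+\delta^j\qquad\text{on }[0,b+g].
\end{equation}
The case $j=1$ is the definition of $\delta$.

Assume \eqref{induct} for some $j<N$. By \eqref{interp}, it also holds for any fixed number of derivatives. The function $rQ$ is a quadratic expression in $U$ and its first derivatives, with coefficients polynomial in $r$. By \eqref{subadd},
\[
Y^j_{k'}\,Y^j_{k-k'}\le\delta^2e^{-(1-\ve)\ell_k}+3\delta^{j+1}.
\]
Sum over $k'$. Division by $r$ costs one derivative on $[0,r_1]$, where $\ell_k$ is constant. We obtain
\begin{equation}\label{source}
|Q_k|_{J+1}\la\delta^2e^{-(1-\ve)\ell_k}+\delta^{j+1}\qquad\text{on }[0,b+g].
\end{equation}

For $|k|<k_0$, the case $j+1$ of \eqref{induct} is trivial, because $\ell_k$ is bounded. For $|k|\ge k_0$, apply Lemma \ref{weighted}(i) on $[\sigma_k,b+g]$, with $Y$ a multiple of $Y_k^{j+1}$. Condition $(\beta)$ holds at $b+g$ by the definition of $\delta$. Condition $(\gamma)$ holds at $\sigma_k$ by Lemma \ref{core} and \eqref{source}. This gives the desired bound for $r\ge\sigma_k$. For $r\le\sigma_k$, it follows from Lemma \ref{core} with $t=\sigma_k$, together with the second inequality in \eqref{interp}.

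This proves \eqref{induct}. The last pass also gives \eqref{source} with $j+1=N$.

\medskip\noindent\emph{Step 2: the resonances remove the linear term.} We show that $|U_k|\la\delta^2$ on $[0,b]$ for every $k$. Let $L=\log(1/\delta)$.

For $|k|<k_0$, this follows from Lemmas \ref{low} and \ref{core} and from \eqref{interp}, since $|Q_k|_{J+1}\la\delta^2$.

For $|k|>C_1L$, it follows from Step 1, since $(1-\ve)\ell_k(b)\ge L$ by \eqref{choices}.

Let $k_0\le|k|\le C_1L$, and take $r_k$ from \eqref{allres}. Apply Lemma \ref{weighted}(i) on $[\sigma_k,r_k]$, with $(\gamma)$ on the left and $(\alpha)$ on the right. Now only the source enters. Using Lemma \ref{core} as before for $r\le\sigma_k$, we get
\[
|U_k|\la\delta^2e^{-(1-\ve)\ell_k}+\delta^N\qquad\text{on }[0,r_k].
\]
Next apply Lemma \ref{weighted}(ii) on $[r_k-1/|k|,\,b+g]$, with $\Lambda=|k|$. The weight there grows faster than the bound \eqref{source}, so it dominates the source. On $[r_k,b]$ we find
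\[
|U_k|\la\big(\delta^2e^{-(1-\ve)\ell_k(r_k)}+\delta^N\big)\,e^{\ell_k(r_k)-\ell_k(b)+\ve R_1|k|}
\le\delta^2+\delta^{N-C_1C_2}\le2\delta^2,
\]
by \eqref{choices}.

Summing over $k$ gives $a(b)\le C_K\delta^{2-C/K}$. This is at most $\delta^{3/2}$ for large $K$ and small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K$ large and then $\ve_0$ small. Lemmas \ref{three} and \ref{gain} give
\[
a(b+g)\le a(b)^{3/4}\le a(b+g)^{9/8}.
\]
Since $a(b+g)<1$, it vanishes. By Lemma \ref{three} again, if $a(r)=0$ for some $r\in[b,R)$, then $a(r+\rho)=0$ for some $\rho>0$. Hence $U=0$ on $C_R$.

Now suppose that $\Psi$ is constant on $\pa M$. The torus $\pa C_R$ touches $\pa M$, and $\Psi$ is radial in $C_R$. So $\Psi$ takes its boundary value on all of $\pa C_R$. Suppose that some point of $\pa C_R$ lies in $M$, and follow the outward radial ray from it until the ray meets $\pa M$. By \eqref{close}, $\Psi$ increases strictly along the way, which is a contradiction. So $\pa C_R\subset\pa M$, and $M=C_R$ because $M$ is connected.
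\end{proof}

\begin{proof}[Proof of Theorem \ref{peaked}]
Take $\Psi$ to be a function of $H$, as in Corollary \ref{cor}. We work away from the axis, so Lemma \ref{core} and the cutoff $\chi$ are not needed. Shrink $[b_1,b_2]$ slightly so that its endpoints are not resonant for $u_*$, and impose \eqref{center} at $b_1$. Every $k$ has two resonant radii in $(b_1,b_2)$ whose distance is bounded below.

Let $g=b_1/2000$, so that $g\ge5(b_2-b_1)$. Let $\delta$ be the supremum of $|U|$ over radii in $[b_1-g,b_2+g]$, and suppose that $\delta>0$. Take $N=2$. On this interval $|Q_k|_{J+1}\la\delta^2$.

For large $|k|$, Lemma \ref{weighted}(i) with $(\alpha)$ at both ends gives $|P|\la\delta^2$ between the two resonant radii. We continue this bound in both directions by Lemma \ref{weighted}(ii). We may also apply Lemma \ref{weighted}(i) on $[b_1-g,b_2+g]$, with $(\beta)$ at both ends. Define $\kappa_\pm$ on this interval as in the proof of Lemma \ref{three}, so that again $\kappa_-\ge0.99\,\kappa_+$. On $[b_1,b_2]$ we obtain
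\[
|P|\la\min\big(\delta^2e^{\kappa_+(b_2-b_1)},\ \delta^2+\delta e^{-\kappa_-g}\big)\le2\delta^{9/5},
\]
because $\kappa_-g\ge4\kappa_+(b_2-b_1)$.

For the remaining finitely many $k$, the compactness argument of Lemma \ref{low}, now on $[b_1,b_2]$, gives $|P|\la\delta^2$. Indeed, if $n\ne0$, then $S<0$ at a resonant radius, and Lemma \ref{sing}(b) applies. If $n=0$, test \eqref{planar} with $\bar\xi$ between two zeros of $\Omega$. This shows that $\xi=0$ there, unless $|m|=1$, in which case $\xi$ is constant there. By Lemma \ref{sing}(b) the same holds on all of $[b_1,b_2]$, and the constant vanishes by our choice of center.

Thus $|U|\le\delta^{3/2}$ on $[b_1,b_2]$. Lemma \ref{three}, applied in both directions, gives $\delta\le\delta^{9/8}$, which is a contradiction. So $U=0$ on the layer.

Outside the layer we conclude as in Theorem \ref{main}. Inside, suppose that $U=0$ on $[r_0,b_2]$ with $r_0>0$. The twist of $\bar u$ is nonzero near $r_0$, because $\tau/r$ is close to that of $u_*$. Since $u\in C^\infty$, we may apply Lemma \ref{three} inward from $r_0$, with whatever $K$ it requires there. Its smallness hypothesis holds for small $\rho$ by continuity. So $U=0$ on a larger interval, and hence all the way to the axis.
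\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Extend $u_*$ to a slightly larger cylinder. By hypothesis there is a rational number $h=n/m$, with $m\ge1$, such that $\Omega+hW$ has no zeros. Let $X=\pa_z-h\pa_\theta$. We use the helical Grad--Shafranov equation \cite{JOKF}. If $X\cdot\nabla\phi=0$ and
\begin{equation}\label{GS}
\div\frac{\nabla\phi}{|X|^2}=\mathcal H'(\phi)-\frac{\mathcal C(\phi)\mathcal C'(\phi)}{|X|^2}+\frac{2h\,\mathcal C(\phi)}{|X|^4},
\end{equation}
then $u=|X|^{-2}(X\times\nabla\phi+\mathcal C(\phi)X)$ is a steady flow, fibered by $\phi$, with Bernoulli function $\mathcal H(\phi)$.

The flow $u_*$ has this form, with $\phi_*'=r(\Omega+hW)$. Since $\phi_*'/r\neq0$, the functions $r^2$, $u_*\cdot X$ and the Bernoulli function of $u_*$ are smooth functions of $\phi_*$. This defines $\mathcal C$ and $\mathcal H$, which we extend smoothly to $\mathbb R$.

On the slice $z=0$, equation \eqref{GS} is a rotation-invariant, uniformly elliptic semilinear equation on a disc. Its $m$-fold symmetric solutions give flows that are $2\pi$-periodic in $z$. The Dirichlet eigenvalues of its linearization at $\phi_*$ decrease strictly with the radius of the disc. So the linearization is invertible on a disc of some radius $R'$ slightly larger than $R_1$.

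The implicit function theorem now gives smooth $2m$-fold symmetric solutions with boundary values $\phi_*(R')+t\cos(2m\theta)$, which tend to $\phi_*$ in every $C^K$ as $t\to0$. Their $t$-derivative at $t=0$ is a nonzero multiple of $\cos(2m\theta)$ on all but a discrete set of circles, so they are not radial for small $t\ne0$. By the $2m$-fold symmetry, the resulting flows are not columnar about any other axis either. Finally, take $\Psi$ to be the function of $\phi$ that equals $r^2$ when $\phi=\phi_*$.
\end{proof}

\end{document}
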